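\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\vbl}{\operatorname{vbl}}
\newcommand{\rk}{\operatorname{rank}}

\title{Every $r$-regular Hamiltonian graph of large degree\\
contains at least $r!/2$ Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h(r)$ be the least number of Hamilton cycles in a Hamiltonian $r$-regular graph. Thomassen proved that $h(r)\ge2$ for large $r$, but the value of $h(r)$ was known only for $r\le3$. We prove that $h(r)=r!/2$ for all sufficiently large $r$, and that $K_{r+1}$ is the only extremal graph. The same conclusion holds for all Hamiltonian graphs with minimum degree at least $r$ and maximum degree at most $\exp(r^{1/2000})$. Following Liu, Liu, and Ning, we use the Local Lemma to find a transversal of a set system on a cycle, and to bound the probabilities of events that it does not exclude. We then control Thomassen's parity argument so that the second Hamilton cycle has more edges than the first in a prescribed sparse subgraph.
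\end{abstract}

\section{Introduction}

We consider only finite graphs without loops or multiple edges. Let $h(G)$ be the number of Hamilton cycles of a graph $G$, and let $h(r)$ be the minimum of $h(G)$ over all Hamiltonian $r$-regular graphs, of any order. The complete graph $K_{r+1}$ shows that $h(r)\le r!/2$. The following problem has been studied by Haythorpe~\cite{Haythorpe} and by Goedgebeur, Jooken, Lo, Seamone, and Zamfirescu~\cite{GJLSZ}, whose notation we use.

\begin{problem}\label{prob}
Determine $h(r)$.
\end{problem}

Clearly $h(2)=1$. Thomason's extension~\cite{Thomason} of Smith's theorem gives $h(r)\ge3$ for odd $r\geq3$, and hence $h(3)=3$. To our knowledge, no other value was known. The inequality $h(4)\ge2$ is Sheehan's conjecture~\cite{Sheehan}. Thomassen~\cite{Th98} proved $h(r)\ge2$ for $r\ge300$, and Haxell, Seamone, and Verstra\"ete~\cite{HSV} proved it for $r\ge23$. The threshold was recently lowered again.

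\begin{theorem}[Liu, Liu, and Ning~\cite{LLN}]
If $r\ge17$, then $h(r)\ge2$.
\end{theorem}

Less is known about the growth of $h(r)$. Hor\'ak and Stacho~\cite{HS} obtained a lower bound that is linear in the degree. Thomassen~\cite{Th96} showed that a \emph{bipartite} Hamiltonian graph of minimum degree $r$ has at least $2^{1-r}r!$ Hamilton cycles. Bradshaw, Halasz, and Stacho~\cite{BHS} proved bounds of factorial type for rainbow Hamilton cycles. Haythorpe~\cite{Haythorpe} conjectured a lower bound for each order when $r\ge5$. This was disproved in~\cite{Zam,GJLSZ}, and Jooken~\cite{Jooken} showed that it fails by an exponential factor. On the other hand, for $4\le r\le7$, no graph in the computer searches of~\cite{Haythorpe,GJLSZ} has fewer Hamilton cycles than $K_{r+1}$.

We solve Problem~\ref{prob} for all large $r$.

\begin{theorem}\label{thm:main}
For all sufficiently large $r$, we have $h(r)=r!/2$, and $K_{r+1}$ is the only $r$-regular graph with exactly $r!/2$ Hamilton cycles.
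\end{theorem}

Regularity can be replaced by a weak bound on the maximum degree.

\begin{theorem}\label{thm:general}
Let $r$ be sufficiently large, and let $G\ne K_{r+1}$ be a Hamiltonian graph with minimum degree at least $r$ and maximum degree at most $\exp(r^{1/2000})$. Then $h(G)\ge(r+1)!/110$.
\end{theorem}

The graph $K_{r+2}$ shows that this is best possible up to the constant. In particular, for large $n$, every Hamiltonian graph of order $n$ and minimum degree $r\ge(\log n)^{2000}$ has at least $r!/2$ Hamilton cycles. The main work is in the next theorem, where the essential point is that the exponent exceeds $r$.

\begin{theorem}\label{thm:large}
Let $G$ be a Hamiltonian graph with minimum degree at least $r$, maximum degree $\Delta$, and at least $3r/2$ vertices. Then
\[
h(G)\ge\left(\frac{r}{10^{20}\log\Delta}\right)^{1.001r}.
\]
\end{theorem}

We have not optimized the constants, and Problem~\ref{prob} remains open for small $r$.

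Logarithms are natural. For a graph $H$ and vertex sets $X,Y$, we let $N_H(X)$ be the set of vertices with a neighbor in $X$, and $e_H(X,Y)$ the number of pairs $(x,y)\in X\times Y$ with $xy\in E(H)$. A set of vertices of a cycle $D$ is \emph{$D$-separated} if any two of its vertices have distance at least $3$ in $D$.

Section~\ref{sec:tools} collects the probabilistic tools. Section~\ref{sec:main} contains the structural reduction, the two random constructions, and the proofs of the three theorems.

\subsection{Outline of proofs of main results}

Thomassen~\cite{Th97,Th98} obtained a second Hamilton cycle from a set that is independent on the first cycle and dominating along the other edges, and found this set by the Local Lemma. We take two ideas from the treatment in~\cite{LLN}. The first is to choose the set as a transversal of a general set system, using a random construction that is independent on the cycle for every outcome. The second, which rests there on work of Harris~\cite{Harris}, is to use the distribution produced by the Local Lemma to control further events. Since our degrees are large, the standard form of this estimate~\cite{HSS} suffices.

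Fix a Hamilton cycle $C$ and call its edges red. We choose a random subgraph $H$ of $G-E(C)$, with edge probability $p=\Theta(\log\Delta/r)$, and call its edges green. After conditioning, $H$ always has large degrees and no overly dense pair of small sets, while any $t$ given edges are green with probability at most $(2p)^t$. We show that for every such $H$, the graph $C\cup H$ has a Hamilton cycle with at least $1.001r$ green edges. A union bound then gives Theorem~\ref{thm:large}.

To find this cycle, take a Hamilton cycle $D$ of $C\cup H$ with as many green edges as possible. The closest earlier result is a theorem of~\cite{GJLSZ}, which gives a second Hamilton cycle in a regular graph through prescribed edges covering fewer than $(1-\varepsilon)r$ vertices. It cannot preserve more than about $r/2$ disjoint edges, which is too few for us. We therefore allow green edges of $D$ to be lost, and arrange instead that every added edge is green and that some deleted edge is red.

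The obstructions to doing this are sets that we call \emph{traps}. One trap can be handled by the edge that the parity argument allows us to fix. A second can be handled by an exchange that changes the sign of a permutation, and so cannot produce a Hamilton cycle. If $D$ has fewer than $1.001r$ green edges, these two devices suffice unless the green edges of $D$ cover barely more than $r$ vertices. We treat that case separately. Finally, graphs with fewer than $3r/2$ vertices are handled by a standard switching argument.

\section{Local Lemma and concentration tools}\label{sec:tools}

Every event $E$ in this section is determined by a specified nonempty set $\vbl(E)$ of variables from a finite independent family. For a finite family $\mathcal B$ of bad events, let $\Gamma(E)$ consist of the members of $\mathcal B\setminus\{E\}$ that share a variable with $E$. We write $\Pr^*$ for probability conditioned on no bad event occurring. The first assertion below is the Local Lemma~\cite{EL}; for the second, see~\cite[Theorem~1.1]{HSS}.

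\begin{theorem}[\cite{EL,HSS}]\label{thm:lll}
Suppose that numbers $x_B\in[0,1)$ satisfy $\Pr(B)\le x_B\prod_{B'\in\Gamma(B)}(1-x_{B'})$ for all $B\in\mathcal B$. Then with positive probability no bad event occurs. Moreover, every event $E$ satisfies
\[
{\Pr}^*(E)\le\Pr(E)\prod_{B\in\Gamma(E)}(1-x_B)^{-1}.
\]
\end{theorem}

As in~\cite{LLN}, we check the hypothesis one variable at a time.

\begin{corollary}\label{cor:lll}
Let $r\ge2$. Suppose that every variable $i$ satisfies
\[
\Lambda(i):=\sum_{B\in\mathcal B:\ i\in\vbl(B)}\Pr(B)\,e^{|\vbl(B)|/r}\le\frac1{2r}.
\]
Then with positive probability no bad event occurs, and $\Pr^*(E)\le e^{|\vbl(E)|/r}\Pr(E)$ for every event $E$.
\end{corollary}

\begin{proof}
Put $x_B=\Pr(B)e^{|\vbl(B)|/r}$. Then $x_B\le1/2$, so $1-x_B\ge e^{-2x_B}$. For every event $E$,
\[
\prod_{B\in\Gamma(E)}(1-x_B)\ge\exp\Bigl(-2\sum_{i\in\vbl(E)}\Lambda(i)\Bigr)\ge e^{-|\vbl(E)|/r}.
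\]
Taking $E\in\mathcal B$ verifies the hypothesis of Theorem~\ref{thm:lll}, and both conclusions follow.
\end{proof}

We also need the Chernoff bounds and the bounded differences inequality.

\begin{lemma}[see~\cite{McD}]\label{lem:conc}
Let $\xi$ be a random variable with mean $\mu$, and let $u>0$.
\begin{enumerate}[label=(\roman*)]
\item If $\xi$ is a sum of independent variables with values in $[0,c]$, then
\[
\Pr(\xi\ge\mu+u)\le\exp\Bigl(-\frac{u^2}{2c(\mu+u/3)}\Bigr),\qquad
\Pr(\xi\le\mu-u)\le\exp\Bigl(-\frac{u^2}{2c\mu}\Bigr).
\]
\item If $\xi$ is a function of $N$ independent variables, and changing one of them changes $\xi$ by at most $c$, then $\Pr(|\xi-\mu|\ge u)\le2\exp(-2u^2/(c^2N))$.
\end{enumerate}
\end{lemma}

\section{Independent transversals and the main theorem}\label{sec:main}

\subsection{Structural reduction}\label{sec:reduction}

Let $S$ be a $D$-separated set. Each $x\in N_D(S)$ has exactly one $D$-neighbor in $S$, which we denote by $g(x)$. The next lemma is a case of Thomassen's parity lemma~\cite{Th97}. We include its proof, which is Thomason's lollipop argument~\cite{Thomason}.

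\begin{lemma}[\cite{Th97}]\label{lem:parity}
Let $D$ be a cycle, let $S\ne\varnothing$ be $D$-separated, and let $x_0\in X:=N_D(S)$. Let $f\colon X\setminus\{x_0\}\to S$ satisfy $f(x)\ne g(x)$ for all $x$. Then there is a nonempty set $X'\subseteq X\setminus\{x_0\}$ such that replacing $xg(x)$ by $xf(x)$ for all $x\in X'$ turns $D$ into a cycle on the same vertex set.
\end{lemma}

\begin{proof}
The graph $D-S$ consists of $|S|$ paths, each with two distinct ends, and $X$ is the set of these ends. Add the edges $xf(x)$ to $D$. Call a Hamilton path of the resulting graph \emph{admissible} if it starts with $g(x_0),x_0$ and contains all edges of $D-S$. Such a path alternates between vertices of $S$ and components of $D-S$. Its last vertex $z$ therefore lies in $X\setminus\{x_0\}$, and it uses neither $zf(z)$ nor $zg(z)$.

For $s\in\{f(z),g(z)\}\setminus\{g(x_0)\}$, add $zs$ and delete the edge from $s$ to its successor on the path. This gives another admissible path, and the operation is reversible. It defines a graph on the admissible paths in which a path has degree $1$ if $z$ is adjacent to $g(x_0)$, and degree $2$ otherwise. The paths of degree $1$ correspond bijectively to the Hamilton cycles containing $g(x_0)x_0$ and $D-S$. The number of these cycles is thus even, so one of them differs from $D$. It contains exactly one of $xf(x)$ and $xg(x)$ for each $x\in X\setminus\{x_0\}$, as required.
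\end{proof}

Now let $C$ be a red cycle and let $H$ be a green graph on $V(C)$, with no edge in common. Let $D$ be a Hamilton cycle of $C\cup H$, and let $M$ be its set of green edges. Given a $D$-separated set $S$, let $S_i$ be the set of vertices of $S$ incident with exactly $i$ edges of $M$. For $s\in S_1$, its \emph{partner} $s^*$ is the vertex with $ss^*\in M$.

A nonempty set $B\subseteq S$ is a \emph{trap} of $S$ if every $s\in B$ is joined by an edge of $M$ to a vertex $x$ with $N_H(x)\cap S\subseteq B$. We call $x$ a \emph{witness} for $s$. Since $S$ is $D$-separated, distinct vertices of $S$ have distinct partners and distinct witnesses.

An \emph{even circuit} is a cyclic sequence $s_1,\ldots,s_\ell$ of distinct vertices of $S_1$, with $\ell\ge2$ even, that has the following two properties. Each $s_i^*s_{i+1}$ is a green edge, and for one of the two orientations of $D$, each $s_i^*$ is the predecessor of $s_i$.

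\begin{lemma}\label{lem:reduction}
Let $S\ne\varnothing$ be $D$-separated, and suppose that every vertex of $N_D(S)$ has a green neighbor in $S$. Suppose also that a set $R$ of one of the following forms meets every trap of $S$:
\begin{enumerate}[label=(\roman*)]
\item $R=\varnothing$;
\item $R=\{s_0\}$, where $s_0\in S_1$;
\item $R=\{s_0,s_1,\ldots,s_\ell\}$, where $s_0\in S_1$ and $s_1,\ldots,s_\ell$ is an even circuit avoiding $s_0$.
\end{enumerate}
Then $C\cup H$ has a Hamilton cycle with more green edges than $D$.
\end{lemma}

\begin{proof}
Give the vertices of $R$ rank $0$. We assign ranks $1,2,\ldots$ to the other vertices of $S$ in turn. While the set $B$ of unranked vertices is nonempty, it is not a trap, because it misses $R$. Hence some $s\in B$ has the property that every vertex joined to $s$ by an edge of $M$ has a green neighbor in $S\setminus B$. Give $s$ the next rank.

Let $x_0=s_0^*$ in cases (ii) and (iii), and let $x_0\in N_D(S)$ be arbitrary in case (i). For $x\in N_D(S)\setminus\{x_0\}$, define $f(x)$ as follows.
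\begin{itemize}
\item If $xg(x)$ is red, let $f(x)$ be any green neighbor of $x$ in $S$.
\item If $xg(x)$ is green and $g(x)\notin R$, let $f(x)$ be a green neighbor of $x$ in $S$ of smaller rank than $g(x)$.
\item Otherwise $x=s_i^*$ for a vertex $s_i$ of the even circuit. Let $f(x)=s_{i+1}$.
\end{itemize}
In each case $xf(x)$ is green and $f(x)\ne g(x)$. Let $X'$ be given by Lemma~\ref{lem:parity}, and let $D'$ be the resulting Hamilton cycle. If $xg(x)$ is red for some $x\in X'$, then $D'$ has more green edges than $D$. Suppose, for a contradiction, that $xg(x)$ is green for all $x\in X'$.

Every vertex of $S$ has degree $2$ in both $D$ and $D'$. So the multisets $\{f(x):x\in X'\}$ and $\{g(x):x\in X'\}$ are equal, and they have the same total rank. For $x\in X'$ we have $\rk f(x)\le\rk g(x)$, with equality only if $g(x)\in R$. Thus we are in case (iii), and $X'\subseteq\{s_1^*,\ldots,s_\ell^*\}$. Equality of the multisets shows that $s_i^*\in X'$ implies $s_{i+1}^*\in X'$. Hence $X'=\{s_1^*,\ldots,s_\ell^*\}$.

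Orient $D$ so that each $s_i^*$ precedes $s_i$. Let $\pi$ be the permutation sending each vertex to its successor, and let $\tau$ be the cycle $(s_1\,s_2\cdots s_\ell)$. The edges of $D'$ are the pairs $\{v,\tau(\pi(v))\}$. Since $\ell$ is even, $\tau\pi$ and $\pi$ have opposite signs. So $\tau\pi$ is not a single cycle on $V(D)$, and $D'$ is disconnected, a contradiction.
\end{proof}

\subsection{Probability space and estimates}\label{sec:prob}

In this subsection and the next, $G$ is a graph with a Hamilton cycle $C$, minimum degree at least $r$, and maximum degree $\Delta$, where $r>10^{20}\log\Delta$. Put
\[
\gamma=10^{-8},\qquad K=\lceil10^{19}\log\Delta\rceil,\qquad p=K/r,\qquad \sigma=4^4/5^5=0.08192.
\]
Then $\Delta\ge r>10^{19}$, $p\le1/2$, and $\gamma^2K\ge1000\log\Delta$.

A spanning subgraph $H$ of $G-E(C)$ is \emph{uniform} if
\begin{enumerate}[label=(U\arabic*)]
\item every vertex has degree at least $(1-\gamma)K$ in $H$;
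\item $e_H(X,Y)\le p|X||Y|+\gamma K(|X|+|Y|)$ whenever $|X|,|Y|\le4r$.
\end{enumerate}

\begin{lemma}\label{lem:sparse}
There is a probability distribution on uniform subgraphs $H$ under which every set $F\subseteq E(G)\setminus E(C)$ lies in $E(H)$ with probability at most $(2p)^{|F|}$.
\end{lemma}

\begin{proof}
Put each edge of $G-E(C)$ in $H$ independently with probability $p$. For each vertex $v$, fix $r-2$ edges of $G-E(C)$ at $v$, and let $B_v$ be the event that fewer than $(1-\gamma)K$ of them are chosen. The expected number chosen is between $K-1$ and $K$. By Lemma~\ref{lem:conc}(i), $\Pr(B_v)\le e^{-\gamma^2K/8}\le\Delta^{-125}$.

Next let $|X|,|Y|\le4r$, and suppose that $G[X\cup Y]$ is connected and has $m$ vertices. Let $B_{X,Y}$ be the event that the inequality in (U2) fails; we omit this event if it is impossible. It depends on at most $|X||Y|\le4rm$ edges. Write $s=|X|+|Y|\ge m$. Each edge contributes at most $2$ to $e_H(X,Y)$, whose mean is at most $p|X||Y|\le2Ks$. Lemma~\ref{lem:conc}(i), with $c=2$ and $u=\gamma Ks$, gives
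\[
\Pr(B_{X,Y})\le e^{-\gamma^2Ks/10}\le\Delta^{-100m}.
\]
A vertex lies in at most $\Delta^{2m}$ connected sets of size $m$, since each is traced by a walk around a spanning tree. Each such set equals $X\cup Y$ for at most $3^m$ pairs. Therefore every edge $i$ satisfies
\[
\Lambda(i)\le2e\Delta^{-125}+\sum_{m\ge1}\bigl(3e^4\Delta^{-98}\bigr)^m\le\frac1{2r}.
\]
By Corollary~\ref{cor:lll}, we may condition on no bad event occurring, and then $F\subseteq E(H)$ has probability at most $(e^{1/r}p)^{|F|}\le(2p)^{|F|}$. Property (U1) now holds. For arbitrary $X,Y$ of size at most $4r$, property (U2) follows by summing over the components of $G[X\cup Y]$.
\end{proof}

We use (U2) only in the following form.

\begin{lemma}\label{lem:expand}
Let $H$ be uniform. Suppose that $X\ne\varnothing$, $|X|,|Y|\le4r$, and $|Y|\le3000|X|$. If $e_H(X,Y)\ge\beta K|X|$, then $|Y|\ge(\beta-3001\gamma)r$.
\end{lemma}

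\begin{proof}
By (U2), $\beta K|X|\le K|X||Y|/r+3001\gamma K|X|$. Divide by $K|X|/r$.
\end{proof}

The next lemma is our counterpart of the transversal theorem of~\cite{LLN}. It also controls the size of each intersection.

\begin{lemma}\label{lem:transversal}
Let $D$ be a Hamilton cycle of $G$. Let $\mathcal A$ be a family of vertex sets of size at most $4r$, with each vertex in at most $3\Delta$ of them. Then there is a $D$-separated set $S$ such that
\[
\bigl||S\cap A|-\sigma|A|\bigr|\le\gamma(|A|+K)\qquad\text{for all }A\in\mathcal A.
\]
\end{lemma}

\begin{proof}
Mark each vertex independently with probability $1/5$. Let $S$ consist of the marked vertices that have no other marked vertex within distance $2$ in $D$. Then $S$ is always $D$-separated, and it contains any given vertex with probability $\sigma$.

For nonempty $A\in\mathcal A$, the quantity $|S\cap A|$ depends on at most $5|A|\le20r$ marks, and each mark changes it by at most $5$. Since $(|A|+K)^2\ge4K|A|$, Lemma~\ref{lem:conc}(ii) shows that the inequality for $A$ fails with probability at most
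\[
2\exp\Bigl(-\frac{2\gamma^2(|A|+K)^2}{125|A|}\Bigr)\le2e^{-8\gamma^2K/125}\le2\Delta^{-64}.
\]
Each mark is involved in at most $15\Delta$ of these events. So $\Lambda(i)\le30e^{20}\Delta^{-63}\le1/(2r)$, and Corollary~\ref{cor:lll} applies.
\end{proof}

\subsection{A Hamilton cycle with many green edges}

\begin{lemma}\label{lem:many}
If $|V(G)|\ge3r/2$ and $H$ is uniform, then $C\cup H$ has a Hamilton cycle with at least $1.001r$ edges in $H$.
\end{lemma}

\begin{proof}
Color $C$ red and $H$ green. Let $D$ be a Hamilton cycle of $C\cup H$ whose set $M$ of green edges is as large as possible, and suppose that $|M|<1.001r$. In each of three cases we verify the hypotheses of Lemma~\ref{lem:reduction}, which contradicts the choice of $D$.

Let $W_i$ be the set of vertices incident with exactly $i$ edges of $M$, and let $W=W_1\cup W_2$. Then
\begin{equation}\label{eq:W}
|W_1|+2|W_2|<2.002r.
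\end{equation}
Put $\rho=\sigma r$ and $\eta=\rho/1000$. Note that $3004\gamma r<\eta$ and $\eta>10^{14}$.

For each vertex $v$, choose a subset of $N_H(v)$ and a subset of $N_H(v)\setminus W$, each as large as possible subject to having size at most $K$. In each case below, we apply Lemma~\ref{lem:transversal} to these sets and at most two \emph{extra sets} of size at most $4r$. The resulting $D$-separated set $S$ has the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item Every vertex has at least $(\sigma-3\gamma)K$ green neighbors in $S$.
\item For $0\le\beta\le1$, a vertex with at least $\beta K$ green neighbors outside $W$ has at least $(\sigma\beta-2\gamma)K$ green neighbors in $S\setminus W$.
\item Every extra set $A$ satisfies $\bigl||S\cap A|-\sigma|A|\bigr|\le5\gamma r<\eta/3$.
\end{enumerate}
By (S1) and Lemma~\ref{lem:expand}, if $X\ne\varnothing$, $|X|,|Y|\le4r$, and $|Y|\le3000|X|$, then
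\begin{equation}\label{eq:expand}
N_H(X)\cap S\subseteq Y\quad\Longrightarrow\quad|Y|\ge\rho-\eta.
\end{equation}
Every trap $B$ of $S$ lies in $W$. Applying \eqref{eq:expand} with $Y=B$ and with $X$ consisting of one witness for each vertex of $B$, we get
\begin{equation}\label{eq:trap}
|B|\ge\rho-\eta\qquad\text{for every trap }B\text{ of }S.
\end{equation}

\medskip\noindent\textbf{Case 1: $|W_2|\le0.94r$.}
Take $W_1$ and $W_2$ as the extra sets. Recall that $S_i=S\cap W_i$, and put $m=\rho-|S_2|$. By (S3) and \eqref{eq:W}, we have $|S_1|+2|S_2|\le2\rho+3\eta$ and $|S_2|\le\rho-59\eta$. Thus
\begin{equation}\label{eq:m}
m\ge59\eta,\qquad|S_1|\le2m+3\eta.
\end{equation}
Also $|S_1\cup S_2|\le3000\eta$, so \eqref{eq:expand} applies whenever $Y\subseteq S_1\cup S_2$ and $\eta\le|X|\le4r$.

Call a set $A\subseteq S_1$ \emph{closed} if $|A|\ge\eta$ and $N_H(s^*)\cap S\subseteq A\cup S_2$ for all $s\in A$. Call an inclusion-minimal closed set a \emph{core}.

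\begin{claim}\label{cl:core}
Every trap contains a core, and there are at most two cores. If $A$ and $A'$ are distinct cores, then $m-\eta\le|A|\le m+5\eta$.
\end{claim}

\begin{proof}
Let $B$ be a trap. The witness for $s\in B\cap S_1$ must be $s^*$. By \eqref{eq:trap}, $|B\cap S_1|\ge m-\eta\ge\eta$. So $B\cap S_1$ is closed and contains a core.

Let $A$ be closed. Apply \eqref{eq:expand} to the partners of the vertices of $A$, with $Y=A\cup S_2$. This gives $|A|\ge m-\eta$. Two distinct cores share fewer than $\eta$ vertices, since otherwise their intersection would be closed. Three distinct cores would therefore give $|S_1|\ge3(m-\eta)-3\eta$, contrary to \eqref{eq:m}. Finally, for distinct cores $A,A'$ we have $|A|\le|S_1|-|A'|+\eta\le m+5\eta$.
\end{proof}

If there is no core, take $R=\varnothing$. If there is exactly one, let $R$ consist of one of its vertices. In both cases $R$ meets every trap. Suppose now that there are two cores $A$ and $A'$, and choose $s_0\in A'$.

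\begin{claim}\label{cl:circuit}
The set $A\setminus\{s_0\}$ contains an even circuit.
\end{claim}

\begin{proof}
Let $q=\lceil7\eta\rceil$. We first note that if $P',Q'\subseteq A$ both have size at least $q$, then $s^*s'$ is green for some $s\in P'$ and $s'\in Q'$. Otherwise the partners of the vertices of $P'$ have all their green neighbors in $S$ inside $(A\cup S_2)\setminus Q'$. By Claim~\ref{cl:core}, this set has size at most $\rho+5\eta-7\eta$, contrary to \eqref{eq:expand}.

We have $|A\setminus\{s_0\}|\ge58\eta-1\ge8q$. So we can orient $D$ in such a way that at least $4q$ vertices of $A\setminus\{s_0\}$ are preceded by their partners. Among these vertices choose disjoint sets $P,Q$ of size $2q$. Form a bipartite digraph with parts $P,Q$ that has an arc from $s$ to $s'$ whenever they lie in different parts and $s^*s'$ is green. Every directed cycle in this digraph is an even circuit.

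If there is no directed cycle, order $P\cup Q$ so that all arcs point forward. Take the shortest initial segment that contains $q$ vertices of one part, say $P$. At least $q$ vertices of $Q$ come after this segment, and they send no arc into it. This contradicts the first paragraph.
\end{proof}

Let $R$ consist of $s_0$ and the circuit from Claim~\ref{cl:circuit}. Then $R$ meets both cores, and hence every trap. Together with (S1), this verifies the hypotheses of Lemma~\ref{lem:reduction} in Case~1.

\medskip
From now on $|W_2|>0.94r$. By \eqref{eq:W},
\[
|W_1|<0.122r,\qquad|W|<1.062r.
\]
Let $U$ be the set of vertices outside $W$ with at least $2K/3$ green neighbors in $W$.

\medskip\noindent\textbf{Case 2: $|W_2|>0.94r$ and $|U|\ge r/20$.}
Choose $U'\subseteq U$ of size $\lceil r/20\rceil$. Let $Z$ be the set of vertices of $W$ with fewer than $K/1000$ green neighbors outside $W$. Then
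\[
e_H(U',Z)\le K|W|/1000\le0.022K|U'|,
\]
so $e_H(U',W\setminus Z)\ge0.64K|U'|$. Lemma~\ref{lem:expand} gives $|W\setminus Z|\ge0.63r$, and hence $|Z|\le0.44r$. Let $Z^+$ be the set of vertices joined to $Z$ by an edge of $M$. Then $|Z^+|\le0.88r$. Take $Z^+$ as the extra set.

Suppose that $S$ has a trap $B$. Since $B\subseteq W$, each witness is a vertex of $W$ with no green neighbor in $S\setminus W$. As $\sigma/1000>2\gamma$, property (S2) shows that each witness lies in $Z$. Hence $B\subseteq S\cap Z^+$, and (S3) gives $|B|\le0.88\rho+\eta$. This contradicts \eqref{eq:trap}. Thus $S$ has no trap, and Lemma~\ref{lem:reduction} applies with $R=\varnothing$.

\medskip\noindent\textbf{Case 3: $|W_2|>0.94r$ and $|U|<r/20$.}
Let $L=N_D(W\cup U)\setminus W$. A vertex of $W_i$ has at most $2-i$ neighbors on $D$ outside $W$. Therefore $|L|\le|W_1|+2|U|\le0.222r$. Since $|V(G)|\ge3r/2$, there is a set $V_0\subseteq V(G)\setminus W$ of size $\lceil0.4r\rceil$. Take $L$ and $V_0$ as the extra sets.

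Start with $S'=S\setminus(W\cup L)$. As long as some $s\in S'$ has a $D$-neighbor $x$ with no green neighbor in the current set $S'$, delete $s$ from $S'$ and record $x$. The recorded vertices are distinct, as $S$ is $D$-separated. They lie outside $W\cup U$, as the deleted vertices lie outside $W\cup L$.

Suppose that at least $j=\lceil\rho/20\rceil$ deletions take place. Let $X$ be the set of the first $j$ recorded vertices, and let $Y$ consist of $S\cap L$ and the first $j$ deleted vertices. By (S3),
\[
|Y|\le0.222\rho+\eta+j<0.28\rho.
\]
By (U1), each $x\in X$ has at least $(1/3-\gamma)K$ green neighbors outside $W$. By (S2), it has at least $(\sigma/3-3\gamma)K$ green neighbors in $S\setminus W$, and all of them lie in $Y$. Lemma~\ref{lem:expand} now gives $|Y|\ge\rho/3-\eta$, a contradiction.

The process therefore stops after fewer than $j$ deletions. The final set satisfies $|S'|\ge|S\cap V_0|-0.28\rho>0$, and every vertex of $N_D(S')$ has a green neighbor in $S'$. Moreover, $S'$ has no trap, because it is disjoint from $W$. Lemma~\ref{lem:reduction} applies to $S'$ with $R=\varnothing$. This completes the last case.
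\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
If $r\le10^{20}\log\Delta$, the claimed bound is at most $1$. Otherwise fix a Hamilton cycle $C$, use the notation of Section~\ref{sec:prob}, and put $t=\lceil1.001r\rceil$. For every Hamilton cycle $D$ of $G$ with at least $t$ edges outside $C$, fix a set $F_D$ of $t$ such edges.

Choose $H$ from the distribution of Lemma~\ref{lem:sparse}. By Lemma~\ref{lem:many}, for every outcome there is a cycle $D$ with $F_D\subseteq E(H)$. The union bound gives $1\le h(G)(2p)^t$. Since $2K\le10^{20}\log\Delta<r$, we conclude that
\[
h(G)\ge\Bigl(\frac r{2K}\Bigr)^t\ge\Bigl(\frac{r}{10^{20}\log\Delta}\Bigr)^{1.001r}.\qedhere
\]
\end{proof}

It remains to treat graphs of small order.

\begin{lemma}\label{lem:dense}
Let $r\ge16$. If $G$ has minimum degree at least $r$ and order $n=r+1+k<3r/2$, then
\[
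h(G)\ge\frac{r!}{2}\Bigl(\frac{r+1}{e^4}\Bigr)^k.
\]
\end{lemma}

\begin{proof}
The complement of $G$ has maximum degree at most $k$, so it has at most $nk/2$ edges. Let $G\subseteq G'\subseteq K_n$, and let $uv\in E(G')\setminus E(G)$. Consider a Hamilton cycle $v_1v_2\cdots v_nv_1$ of $G'$ with $v_1=v$ and $v_n=u$. The number of indices $i\in\{2,\ldots,n-2\}$ for which $uv_i$ and $vv_{i+1}$ are both edges of $G$ is at least
\[
n-3-2k=r-2-k\ge r/2-2\ge n/4.
\]
Each such index gives a Hamilton cycle $v_1\cdots v_iv_nv_{n-1}\cdots v_{i+1}v_1$ of $G'-uv$.

A given Hamilton cycle of $G'-uv$ arises at most twice in this way. Indeed, once its orientation is chosen, $v_i$ and $v_{i+1}$ are the predecessors of $u$ and $v$, and they determine the original cycle. Hence $h(G')\le(1+8/n)\,h(G'-uv)$. Deleting the edges of the complement of $G$ from $K_n$ one at a time, we obtain
\[
h(G)\ge(1+8/n)^{-nk/2}\,\frac{(n-1)!}{2}\ge e^{-4k}(r+1)^k\,\frac{r!}{2}.\qedhere
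\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:general} and~\ref{thm:main}]
Let $G$ satisfy the hypotheses of Theorem~\ref{thm:general}, and let $n$ be its order. Since $G\ne K_{r+1}$, we have $n\ge r+2$. If $n<3r/2$, then Lemma~\ref{lem:dense} applies with $k\ge1$. For $r+1\ge e^4$ it gives
\[
h(G)\ge\frac{(r+1)!}{2e^4}\ge\frac{(r+1)!}{110}.
\]
If $n\ge3r/2$, then Theorem~\ref{thm:large} and $\log\Delta\le r^{0.0005}$ give, for large $r$,
\[
h(G)\ge\bigl(10^{-20}r^{0.9995}\bigr)^{1.001r}\ge r^{1.0004r}\ge(r+1)!.
\]
This proves Theorem~\ref{thm:general}.

For large $r$, we have $r\le\exp(r^{1/2000})$ and $(r+1)!/110>r!/2$. So every Hamiltonian $r$-regular graph other than $K_{r+1}$ has more than $r!/2$ Hamilton cycles. Since $h(K_{r+1})=r!/2$, Theorem~\ref{thm:main} follows.
\end{proof}

\section*{Statement of AI}
This paper, including its proofs, was written by an AI system. It has not been refereed.

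\end{document}
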